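\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}

\begin{document}
\title[Bound States and Solitons]{Bound States and Solitons of Uniformized Hartree Equations with Generic Pair Interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Uniformization replaces the Hartree equation by linear $n$-body problems and looks for solitons among their bound states. It is shown that for generic pair potentials an $n$-body Schr\"odinger operator has no eigenvalues embedded in the continuous spectrum, apart from a parity exception for identical particles. The proof generates an $n$-body force from rapidly oscillating pair potentials in order $n(n-1)/2$ of perturbation theory. Two consequences are derived for bosons in dimension $d\ge3$. In the mean-field limit every eigenvector is a condensate in a Hartree ground state. Every solution of the uniformized equation resolves, as $t\to\infty$, into free particles and a bounded number of ground-state solitons.
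\end{abstract}

\maketitle

\section{Introduction}

In exactly solvable models, a bound state of many bosons has the shape of a soliton of the mean-field equation \cite{CD}. Belavkin and Maslov \cite{BM} proposed to turn this into a general method. One replaces the nonlinear equation by its uniformization, a sequence of linear $n$-body equations, and recovers solitons from the eigenvectors for large $n$. Their argument is formal. It leaves open which eigenvectors give solitons and which solitons are obtained.

The bottom of the spectrum is now well understood. States of almost minimal energy condense in minimizers of the Hartree functional \cite{LNR}, and their fluctuations are described by Bogoliubov theory, also in the translation-invariant case \cite{BS}. For trapped systems, some eigenvalues have been associated with other stationary solutions \cite{NS}. These results do not describe an arbitrary eigenvector.

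There is a parallel question about the dynamics. The soliton resolution conjecture asserts that a generic solution of the nonlinear equation separates into radiation and solitons. The partial results \cite{Tao,SW} do not identify the non-radiating part with solitons; see also the discussion in \cite{HJW}. For the linear $n$-body equation, asymptotic completeness \cite{SS,Graf} does separate every solution into free particles and bound clusters, but it does not say what these clusters are.

Both questions reduce to one about embedded eigenvalues, because a cluster with a macroscopic excitation energy lies far above the threshold for emitting a particle. Such eigenvalues are expected to disappear under a generic perturbation. Agmon, Herbst and Skibsted \cite{AHS} proved this for non-threshold eigenvalues of generalized $n$-body operators, where one may perturb by a potential depending on all internal coordinates at once. For pair potentials, Fermi's golden rule tests only a two-body marginal of the product of the bound state with a scattering state, and this marginal may vanish. To our knowledge, generic absence of embedded eigenvalues has remained open in that case.

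We prove it for all $n$, for distinguishable particles, bosons and fermions, including eigenvalues at thresholds (Theorem \ref{T1}). It follows that for a generic interaction every bosonic eigenvector gives a soliton in the mean-field limit, and that only ground states are obtained (Theorem \ref{T2}). Hence the uniformized equation has a soliton resolution, for all initial data, in which every cluster is a ground-state soliton (Theorem \ref{T3}).

The method is as follows. If an embedded eigenvalue survives all small changes of the pair potential, the perturbation equations are solvable to every order. We use one rapidly oscillating perturbation for each edge of the complete graph on $n$ points, with frequencies that cancel only when all edges are present. The last equation then contains an $n$-body potential concentrated near a prescribed configuration, and its solvability contradicts unique continuation. The production of many-body terms at high order is familiar from perturbative gadgets \cite{JF}, and the use of mixed derivatives resembles higher-order linearization in inverse problems \cite{KLU}. The Baire category argument and the final appeal to unique continuation follow the strategy of \cite{AHS}.

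The results have two limitations. Our potentials are smooth and rapidly decreasing, and genericity is not claimed within the class of radial potentials. Also, Theorem \ref{T3} takes $t\to\infty$ before the mean-field limit, so it does not prove soliton resolution for the Hartree equation itself.

We first introduce the equations and state the spectral theorem. We then prove it and apply it to solitons. Two analytic lemmas are proved in the Appendix.

\section{Hartree Equations and Uniformized Hamiltonians}

\subsection{ \ }

Let $\cW$ be the Fr\'echet space of real even Schwartz functions on $\R^d$. A subset of $\cW$ is \emph{residual} if it contains a countable intersection of dense open sets; it is then dense. For $w\in\cW$ the Hartree equation and its energy are
\begin{equation}\label{hartree}
\ii\partial_t\psi=-\Delta\psi+(w*|\psi|^2)\psi,\qquad
\cE(u)=\int|\nabla u|^2+\frac12\int(w*|u|^2)|u|^2 .
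\end{equation}
Put $e(m)=\inf\{\cE(u):\|u\|^2=m\}$, where $\|\cdot\|$ is the $L^2$ norm. For $m>0$ let $\cM_m\subset H^1$ be the set of minimizers, which may be empty. Its elements $Q$ are the \emph{ground states}. Each generates a soliton $e^{-\ii\mu t}Q$ and its Galilean boosts.

The uniformization \cite{BM} of \eqref{hartree} with parameter $1/N$ is the sequence of operators
\begin{equation}\label{unif}
-\sum_{i=1}^n\Delta_{x_i}+\frac1N\sum_{i<j}w(x_i-x_j).
\end{equation}
After removal of the centre of mass, \eqref{unif} becomes $H_n(w/N)$, where
\[
H_n(w)=-\Delta+\sum_{i<j}w(x_i-x_j)\quad\text{on }L^2(X),\qquad X=\Big\{x\in(\R^d)^n:\sum_i x_i=0\Big\}.
\]
We identify functions on $X$ with translation-invariant functions on $(\R^d)^n$.

\subsection{ \ }

The operator $H_n$ commutes with the group $\Gamma$ generated by the permutations of the particles and the reflection $x\mapsto-x$. Fix the statistics $\vartheta=1$ (bosons) or $\vartheta=-1$ (fermions), and a parity $\pi=\pm1$. The \emph{sector} $(\vartheta,\pi)$ consists of the functions that are multiplied by $\vartheta$ under each transposition and by $\pi$ under the reflection.

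Let $E_m(w)$ be the bottom of the spectrum of $H_m(w)$ for the statistics $\vartheta$, with $E_1=0$. It is continuous in $w$. By the HVZ theorem \cite{RS}, the essential spectrum for this statistics is $[\Sigma_n,\infty)$, where
\begin{equation}\label{hvz}
\Sigma_n=\min_{1\le m<n}(E_m+E_{n-m}).
\end{equation}
Two identical clusters in the same state can be emitted only with parity $\vartheta^{n/2}$. This selection rule leads to the following definition.

\begin{definition}
If $n\ge4$ is even and $\pi\ne\vartheta^{n/2}$, let $\Sigma_n^\pi$ be the minimum \eqref{hvz} with $m=n/2$ omitted. In all other cases let $\Sigma_n^\pi=\Sigma_n$.
\end{definition}

In particular, $\Sigma_n^\pi\le E_{n-1}\le0$.

\begin{theorem}\label{T1}
Let $d\ge1$.

\textup{(a)} For $w$ in a residual subset of $\cW$, every $n\ge2$ and every sector $(\vartheta,\pi)$, all eigenvalues of $H_n(w)$ in that sector are strictly less than $\Sigma_n^\pi(w)$.

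\textup{(b)} Consider $n$ distinguishable particles with given positive masses and real Schwartz pair potentials $w_{ij}$. For a residual set of families $(w_{ij})$, the Hamiltonian with the centre of mass removed has no eigenvalue in its essential spectrum.
\end{theorem}

\subsection{ \ }

A \emph{channel} is a partition of the particles into clusters, together with an eigenfunction of the internal Hamiltonian of each cluster with more than one particle. Its energy is the sum of the corresponding eigenvalues. The set $\cT_n(w)$ of \emph{thresholds} consists of the energies of the channels with at least two clusters, with no symmetry imposed.

If $E_m$ is not an eigenvalue for the given statistics, then $E_m=\Sigma_m$. By repeated splitting, $\Sigma_n^\pi$ is therefore the energy of a channel whose cluster states have the statistics $\vartheta$. We take these states to have definite parity, and to be equal if the channel consists of two clusters of the same size.

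Write $H=H_n(w)$ and $D=x\cdot\nabla+\frac12\dim X$. We use the following known facts.

\begin{enumerate}
\item[(F1)] If $\lambda\notin\cT_n(w)$, there are $c>0$, a compact operator $K$ and a real $\chi\in C_c^\infty(\R)$, equal to $1$ near $\lambda$, with $\chi(H)[H,D]\chi(H)\ge c\chi(H)^2-K$. This is the Mourre estimate \cite{PSS}.
\item[(F2)] An eigenfunction with eigenvalue outside $\cT_n(w)$ decays exponentially \cite{FH}. By elliptic regularity it is a Schwartz function.
\item[(F3)] A solution of $(H-\lambda)\varphi=0$ that vanishes on a nonempty open set vanishes identically, and $H_2(w)$ has no positive eigenvalues \cite{RS}.
\end{enumerate}

\section{Instability of Embedded Eigenvalues}

\subsection{ \ }

We begin by separating eigenvalues from thresholds.

\begin{proposition}\label{P1}
The set $\cG_0$ of $w\in\cW$ such that no $H_n(w)$ has an eigenvalue in $\cT_n(w)$ is residual.
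\end{proposition}

\begin{proof}
Fix $n$, a partition into at least two clusters, an integer $R$, and $\eta=1/(10n^2)$. Let the index $c$ run over the whole system ($c=0$) and the clusters with more than one particle. Let $L_c$ be the number of pairs in $c$. Consider the set $F$ of $w$ for which there are normalized eigenfunctions $\Psi_c$, with eigenvalues $\lambda_c$, such that
\[
|\lambda_c|\le R,\qquad \lambda_0=\sum_{c\ne0}\lambda_c,\qquad \int_{|x|\le R}|\Psi_c|^2\ge1-\eta .
\]
The complement of $\cG_0$ is a countable union of such sets. Each is closed, because the eigenfunctions are bounded in $H^2$ and hence locally compact in $L^2$.

Suppose $F$ has an interior point $w$. Choose $b\in\cW$ with $0\le b\le1$ and $b=1$ on $|z|\le2R$. Then $w+sb\in F$ for all small $s$. By local compactness there are $s\ne s'$ for which $\Psi_c(s)$ and $\Psi_c(s')$ differ by at most $\sqrt\eta$ in $L^2(|x|\le R)$, for every $c$. It follows that $|\langle\Psi_c(s),\Psi_c(s')\rangle|\ge1/2$. With $B_c$ the sum of $b(x_i-x_j)$ over the pairs in $c$, we have
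\[
(\lambda_c(s)-\lambda_c(s'))\langle\Psi_c(s),\Psi_c(s')\rangle=(s-s')\langle\Psi_c(s),B_c\Psi_c(s')\rangle .
\]The function $B_c-L_c$ vanishes on $|x|\le R$ and is bounded by $L_c$. So the difference quotient of $\lambda_c$ is within $2\eta L_c$ of $L_c$. The relation between the eigenvalues now gives $1\le L_0-\sum_{c\ne0}L_c\le4\eta L_0<1$, a contradiction.
\end{proof}

Together with (F3), this proves Theorem \ref{T1}(a) for $n=2$. From now on we fix $n\ge3$ and a sector, and write $H(w)=H_n(w)$.

\subsection{ \ }

Put $\langle x\rangle=(1+|x|^2)^{1/2}$ and $\|u\|_s=\|\langle x\rangle^su\|$. Let $\cR$ be the Fr\'echet space of functions with all these norms finite, and let $\cD=\{u\in\cR:\Delta u\in\cR\}$. The following estimate is proved in the Appendix.

\begin{proposition}\label{P2}
Let $w_0\in\cG_0$, let $\lambda_0$ be an eigenvalue of $H(w_0)$, and let $\Pi$ be the orthogonal projection onto its full eigenspace in $L^2(X)$. There are an open neighbourhood $U$ of $w_0$ and a compact interval $I$, with $\lambda_0$ in its interior, such that for $w\in U$, $\lambda\in I$, $u\in\cD$ and integers $s\ge0$,
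\begin{align}
\|u\|_s&\le C_s\big(\|(H(w)-\lambda)u\|_{s+1}+\|u\|\big),\label{est1}\\
\|u\|_s&\le C_s\|(H(w)-\lambda)u\|_{s+2}\qquad\text{if }\Pi u=0.\label{est2}
\end{align}
\end{proposition}

We take $U$ bounded in the supremum norm. By \eqref{est1}, the normalized eigenfunctions in $\cD$ with $(w,\lambda)\in U\times I$ then form a relatively compact subset of $\cR$.

Suppose that $w_0\in\cG_0$ has an eigenvalue $\lambda_0\ge\Sigma_n^\pi(w_0)$ in the sector. The inequality is strict, since $\Sigma_n^\pi$ is a threshold. We may thus shrink $U$ and $I$ so that $\min I>\Sigma_n^\pi(w)$ on $U$. Define
\[
F=\{w\in U:\ H(w)\text{ has an eigenfunction in $\cD$, in the sector, with eigenvalue in }I\}.
\]
This set is relatively closed in $U$. By separability, countably many sets $U\times I$ cover all such pairs $(w_0,\lambda_0)$. By (F2), the corresponding sets $F$ cover all $w\in\cG_0$ for which Theorem \ref{T1}(a) fails in this sector. It therefore suffices to show that \emph{$F$ has empty interior}. We assume the contrary.

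\begin{proposition}\label{P3}
If $F$ has an interior point, there are $w\in F\cap\cG_0$ and an eigenfunction $\Psi$ of $H=H(w)$ in the sector, with eigenvalue $\lambda\in I$, that have the following property. Let $(b_l)_{l\in\cL}$ be any finite family of complex even Schwartz functions, and let $B_l=\sum_{p<q}b_l(x_p-x_q)$. Then for $\emptyset\ne S\subset\cL$ there are $\lambda_S\in\mathbb C$ and $\Psi_S\in\cD$, with $\Psi_S\perp\ker(H-\lambda)$, such that
\begin{equation}\label{rec}
(H-\lambda)\Psi_S=-\sum_{l\in S}B_l\Psi_{S\setminus l}+\sum_{\emptyset\ne T\subset S}\lambda_T\Psi_{S\setminus T},\qquad\Psi_\emptyset=\Psi .
\end{equation}
\end{proposition}

\begin{proof}
Let $r(w')$ be the total multiplicity of the eigenvalues of $H(w')$ in $I$, counting eigenfunctions in $\cD$ and in the sector. By compactness, $r$ is bounded and upper semicontinuous. It is therefore constant and positive near a point where it attains its minimum over the interior of $F$.

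On that neighbourhood, any limit of orthonormal eigenbases is an orthonormal eigenbasis. So the eigenvalues, listed with multiplicity, are continuous. Restrict to the open subset where the number of distinct eigenvalues is maximal. There the lowest eigenvalue $\lambda(w')$ has constant multiplicity and a norm-continuous eigenprojection.

Choose $w\in\cG_0$ in this subset, and an eigenfunction $\Psi$ in the sector for $\lambda=\lambda(w)$. Apply Proposition \ref{P2} again at $(w,\lambda)$, with $\Pi$ the projection onto $\ker(H-\lambda)$. For $w'$ near $w$ there is a unique $\Psi(w')$ in the chosen eigenspace with $\Pi\Psi(w')=\Psi$. It is continuous with values in $\cR$.

We claim that $\lambda(w')$ and $\Psi(w')$ are smooth along each finite-dimensional family $w'=w+\sum t_lb_l$ with real $b_l$. The identity used in Proposition \ref{P1} gives
\begin{equation}\label{hf}
\partial_l\lambda(t)=\langle\Psi(t),B_l\Psi(t)\rangle/\|\Psi(t)\|^2 .
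\end{equation}
Put $A(t)=H(w')-\lambda(t)$. Suppose $u(t)\in\cD$ is continuous in $\cR$, that $\Pi u(t)=0$, and that $A(t)u(t)=g(t)$ with $g$ of class $C^1$ in $\cR$. By \eqref{est2}, the difference quotients of $u$ are Cauchy in $\cR$. Their limit satisfies $A\partial_lu=\partial_lg-(\partial_lA)u$ and is continuous, again by \eqref{est2}. Apply this to $u=\Psi(t)-\Psi$ and successively to its derivatives, using \eqref{hf} to gain one derivative of $\lambda$ at each step. This proves the claim.

Differentiating $A(t)\Psi(t)=0$ once in each $t_l$, $l\in S$, at $t=0$ gives \eqref{rec}. The derivatives are multilinear in the $b_l$, so \eqref{rec} extends to complex $b_l$.
\end{proof}

Fix these $w$, $\lambda$ and $\Psi$. The inequality $\lambda>\Sigma_n^\pi(w)$ enters only through the next statement, also proved in the Appendix.

\begin{proposition}\label{P4}
There is a nonzero solution $\varphi$ of $(H-\lambda)\varphi=0$ in the sector, with $\|\varphi\|_{-s}<\infty$ for some $s$ and $\langle\varphi,\Psi\rangle=0$.
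\end{proposition}

The product $\bar\varphi\Psi$ is smooth and $\Gamma$-invariant. By (F3) it is nonzero on some open set.

\subsection{ \ }

Let $\cL$ be the set of pairs $l=(i,j)$ with $i<j$, and let $L=|\cL|$. Put $r_l=\epsilon_i-\epsilon_j$, where $\epsilon_1,\dots,\epsilon_n$ is the standard basis of $\R^n$. Choose real numbers $k_l$ such that
\begin{equation}\label{flow}
\sum_{l\in\cL}k_lr_l=0,\qquad \sum_{l\in S}k_lr_l\ne0\quad\text{for }\emptyset\ne S\subsetneq\cL .
\end{equation}
This is possible. For each such $S$, some triangle has an edge in $S$ and an edge outside $S$. The unit flow around that triangle satisfies the first condition, and the second one for this $S$. So we need only avoid finitely many proper subspaces of the solution space of the first condition.

Next choose $y\in X$ with $\bar\varphi\Psi(y)\ne0$ and
\begin{equation}\label{generic}
\sum_i c_iy_i\ne0\quad\text{for all }c\in\mathbb Z^n\setminus\{0\}\text{ with }\sum_i c_i=0,\ \sum_i|c_i|\le2n .
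\end{equation}
Again only finitely many proper subspaces are excluded. For $l=(i,j)$ put $d_l=y_i-y_j$. Let $a_l\ge0$ be a smooth function supported in the ball of radius $\delta$ about $d_l$, with $a_l(d_l)>0$. For small $\delta$,
\begin{equation}\label{nonzero}
\int_X\bar\varphi\Psi A\ne0,\qquad\text{where }A(x)=\prod_{i<j}a_{(i,j)}(x_i-x_j),
\end{equation}
because $A$ is nonnegative and supported near $y$.

\begin{definition}
A \emph{placement} $P$ of $S\subset\cL$ assigns an ordered pair $(p_l,q_l)$ of distinct particles to each $l\in S$. It is \emph{admissible} if the set
\[
\Omega_P=\{x\in X:|x_{p_l}-x_{q_l}-d_l|\le\delta\text{ for all }l\in S\}
\]
is nonempty. Its amplitude $A_P$ and frequency $K_P\in X$ are given by
\[
A_P(x)=\prod_{l\in S}a_l(x_{p_l}-x_{q_l}),\qquad K_P\cdot x=\sum_{l\in S}k_l\,(x_{p_l}-x_{q_l})^1,
\]
where $z^1$ is the first coordinate of $z\in\R^d$.
\end{definition}

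\begin{proposition}\label{P5}
Let $\delta$ be small and let $P$ be an admissible placement of $S$. If $\emptyset\ne S\subsetneq\cL$, then $K_P\ne0$. If $S=\cL$, then $K_P=0$ and $A_P=A\circ\gamma$ for some $\gamma\in\Gamma$.
\end{proposition}

\begin{proof}
Regard $P$ as an oriented multigraph on the particles. A simple cycle has length at most $n$, and the signed sum of $x_{p_l}-x_{q_l}$ along it is zero. Hence the signed sum of the $d_l$ has norm at most $n\delta$. For small $\delta$, \eqref{generic} forces the signed sum of the $r_l$ to vanish. Consequently there are $\xi_1,\dots,\xi_n\in\mathbb Z^n$ with
\[
\xi_{p_l}-\xi_{q_l}=r_l\qquad(l\in S).
\]
If $K_P=0$, then $\sum_{l\in S}k_l(\epsilon_{p_l}-\epsilon_{q_l})=0$. Applying the linear map $\epsilon_p\mapsto\xi_p$ gives $\sum_{l\in S}k_lr_l=0$. The first assertion follows from \eqref{flow}.

Now let $S=\cL$. The vectors $\pm r_l$ are distinct, so each unordered pair of particles carries exactly one label. Thus all differences $\xi_p-\xi_q$ have the form $\epsilon_i-\epsilon_j$, and the vectors $\alpha_p=\xi_p-\xi_1$, $p\ge2$, have pairwise scalar product $1$.

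Two such vectors share either their positive or their negative entry. Suppose $\alpha_2=\epsilon_i-\epsilon_j$ and $\alpha_3=\epsilon_i-\epsilon_{j'}$. Any further $\alpha_p$ also has its positive entry at $i$, since otherwise it would need negative entries at both $j$ and $j'$. The other case is symmetric. Hence $\xi_p=\mathrm{const}\pm\epsilon_{\sigma(p)}$, with a permutation $\sigma$ and a common sign. So $P$ is obtained from the placement $(p_l,q_l)=l$ by permuting the particles and possibly reversing all pairs. The second assertion follows, using the first condition in \eqref{flow}.
\end{proof}

\subsection{ \ }

Fix $\delta$ so small that \eqref{nonzero} and Proposition \ref{P5} hold. We apply Proposition \ref{P3} with
\[
b_l(z)=a_l(z)e^{\ii\kappa k_lz^1}+a_l(-z)e^{-\ii\kappa k_lz^1},\qquad\kappa\to\infty .
\]
Then $B_l=\sum_{p\ne q}a_l(x_p-x_q)e^{\ii\kappa k_l(x_p-x_q)^1}$, which is bounded uniformly in $\kappa$.

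An \emph{$S$-expansion} is an asymptotic series in $\cR$ of the form
\[
\sum_Pe^{\ii\kappa K_P\cdot x}\sum_{j\ge0}\kappa^{-j}u_{P,j},
\]
where $P$ runs over the admissible placements of $S$ and each $u_{P,j}$ is a Schwartz function supported in $\Omega_P$.

\begin{proposition}\label{P6}
For $S\subsetneq\cL$, the function $\Psi_S$ has an $S$-expansion with leading term
\begin{equation}\label{lead}
(-1)^{|S|}\kappa^{-2|S|}\sum_Pc_P\,e^{\ii\kappa K_P\cdot x}A_P\Psi,\qquad c_P>0 .
\end{equation}
If $S$ is also nonempty, then $\lambda_S=O(\kappa^{-\infty})$.
\end{proposition}

\begin{proof}
For $S=\emptyset$ take $c_P=1$. Let $S\ne\emptyset$, and assume the assertion for its proper subsets. Then $f_S=\sum_{l\in S}B_l\Psi_{S\setminus l}$ has an $S$-expansion with leading term
\begin{equation}\label{source}
(-1)^{|S|-1}\kappa^{2-2|S|}\sum_Pc'_P\,e^{\ii\kappa K_P\cdot x}A_P\Psi,\qquad c_P'=\sum_{l\in S}c_{P\setminus l}>0 ,
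\end{equation}
and \eqref{rec} becomes
\begin{equation}\label{short}
(H-\lambda)\Psi_S=-f_S+\lambda_S\Psi+O(\kappa^{-\infty}).
\end{equation}
By Proposition \ref{P5}, all $K_P$ are nonzero. So the scalar product of any $S$-expansion with a fixed Schwartz function is $O(\kappa^{-\infty})$. Pairing \eqref{short} with $\Psi$ gives $\lambda_S=O(\kappa^{-\infty})$.

For $K\ne0$ we have
\[
(H-\lambda)\big(e^{\ii\kappa K\cdot x}u\big)=e^{\ii\kappa K\cdot x}\big(\kappa^2|K|^2-2\ii\kappa K\cdot\nabla+H-\lambda\big)u .
\]
The operator in parentheses can be inverted to any order in $1/\kappa$ by a finite Neumann series. The terms of this series are differential operators that preserve the Schwartz class and supports. For every $M$ we thus obtain a truncated $S$-expansion $Z_M$ with $(H-\lambda)Z_M=-f_S+O(\kappa^{-M})$. Its leading term is \eqref{lead}, with $c_P=c_P'/|K_P|^2$.

The kernel of $H-\lambda$ is finite-dimensional and consists of Schwartz functions, so $\Pi Z_M=O(\kappa^{-\infty})$. Applying \eqref{est2} to $\Psi_S-(1-\Pi)Z_M$ gives $\Psi_S=Z_M+O(\kappa^{-M})$ in $\cR$.
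\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Formulas \eqref{source} and \eqref{short} also hold for $S=\cL$, since they use only proper subsets. Pair \eqref{short} with $\varphi$. Both $\langle\varphi,(H-\lambda)\Psi_\cL\rangle$ and $\langle\varphi,\Psi\rangle$ vanish, so $\langle\varphi,f_\cL\rangle=O(\kappa^{-\infty})$.

Multiply by $\kappa^{2L-2}$ and let $\kappa\to\infty$. By Proposition \ref{P5} and the $\Gamma$-invariance of $\bar\varphi\Psi$,
\[
0=\sum_Pc_P'\int_X\bar\varphi\Psi A_P=\Big(\sum_Pc'_P\Big)\int_X\bar\varphi\Psi A .
\]
The sum is nonempty and its terms $c_P'$ are positive. This contradicts \eqref{nonzero}. Thus $F$ has empty interior, and (a) follows by intersecting over $n$ and the sectors.

For (b), use the mass metric on $X$, in which the kinetic energy is again $-\Delta$, and take $\Gamma$ trivial. Replace $\Sigma_n^\pi$ by the bottom of the essential spectrum. In Proposition \ref{P1}, add $sb$ to every $w_{ij}$, with $b=1$ on a large enough ball. In the present subsection, perturb only $w_l$ by $a_l(z)e^{\ii\kappa k_lz^1}$. Then each $S$ has the single placement $(p_l,q_l)=l$, and Proposition \ref{P5} reduces to \eqref{flow}. All other steps are unchanged, except that no symmetrization is needed in Proposition \ref{P4}.
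\end{proof}

\section{Solitons of the Uniformized Equation}

\subsection{ \ }

In this section $d\ge3$ and the particles are bosons. Let $\cG$ be the set of $w$ such that Theorem \ref{T1}(a) holds for $w/N$ for every positive integer $N$. It is residual.

Let $\Psi$ be a symmetric eigenvector of $H_n(w/N)$, with eigenvalue $\lambda$. Fix the translation by setting $x_n=0$, and normalize $|\Psi|^2$ as a probability density for $(x_1,\dots,x_{n-1})$. We write $\mathbb P$ and $\E$ for the corresponding probability and expectation. For $Y=(x_2,\dots,x_{n-1})$, the wave function of the first particle, normalized to mass $n/N$, is
\[
u_Y(x)=\sqrt{n/N}\;\frac{\Psi(x,Y,0)}{\|\Psi(\cdot,Y,0)\|}.
\]
It plays the role of the contraction of two neighbouring eigenvectors in \cite{BM}.

\begin{definition}
The eigenvector $\Psi$ is a \emph{$\delta$-soliton} if there is $m>0$ with $\cM_m\ne\emptyset$ and
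\[
|n/N-m|\le\delta,\qquad|\lambda/N-e(m)|\le\delta,\qquad
\mathbb P\big(\operatorname{dist}_{H^1}(u_Y,\cM_m)>\delta\big)\le\delta .
\]
\end{definition}

\begin{theorem}\label{T2}
Let $w\in\cG$ and $\delta>0$. For all sufficiently large $N$ and all $2\le n\le N$, every symmetric eigenvector of $H_n(w/N)$ is a $\delta$-soliton.
\end{theorem}

Theorem \ref{T1} gives $\lambda<E_{n-1}(w/N)\le0$. Product trial states then give
\begin{equation}\label{upper}
\lambda/N\le e\big((n-1)/N\big)+O(1/N).
\end{equation}
This is the only place where genericity is used. It remains to show that these inequalities imply condensation, which is close to the results of \cite{LNR,BS}. We give a direct proof that allows translation invariance and the borderline case $e(m)=0$.

\subsection{ \ }

We first exclude dilute bound states. Put
\[
\omega(z)=\frac1{1+|z|^2},\qquad \Theta_R(x)=\frac1{N^2}\sum_{i\ne j}\omega\Big(\frac{x_i-x_j}R\Big).
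\]
The function $\Theta_R$ increases with $R$, with limit $n(n-1)/N^2$.

\begin{proposition}\label{P7}
There are $\eta,C>0$, depending only on $w$, such that for large $N$ every symmetric eigenvector of $H_n(w/N)$ with $2\le n\le N$ and $\lambda<0$ satisfies
\[
n(n-1)/N^2>2\eta,\qquad \mathbb P(\Theta_1\le\eta)\le CN^{-2}.
\]
\end{proposition}

\begin{proof}
Let $v$ be supported in $\{\Theta_1\le2\eta\}$. Fix all particles except $x_i$, and put $V=N^{-1}\sum_{j\ne i}|w|(\cdot-x_j)$. Then $\|V\|_{L^1}+\|V\|_{L^\infty}\le C$. Unless $v$ vanishes for all $x_i$, we also have $\|V\|^2\le C(\eta+1/N)$, because $|w|*|w|\le C\omega$. By interpolation, $V$ is small in $L^{d/2}$ when $\eta$ is small and $N$ is large. Sobolev's inequality in $x_i$, summed over $i$, gives
\begin{equation}\label{dilute}
\langle v,H_n(w/N)v\rangle\ge\tfrac12\|\nabla v\|^2 .
\end{equation}
If $n(n-1)/N^2\le2\eta$, this applies to $\Psi$ and contradicts $\lambda<0$.

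Choose a smooth $\chi$ equal to $1$ on $[0,\eta]$ and to $0$ on $[2\eta,\infty)$. Put $\chi_k=\chi(\Theta_{2^k})$ for $k\ge0$. The eigenvalue equation gives
\[
\langle\chi_k\Psi,(H_n(w/N)-\lambda)\chi_k\Psi\rangle=\E|\nabla\chi_k|^2 .
\]
By \eqref{dilute}, $\|\nabla(\chi_k\Psi)\|^2\le2\E|\nabla\chi_k|^2$. On the other hand, Hardy's inequality in $x_i$ with centre $x_j$, averaged over $j$ and summed over $i$, gives $\|\nabla v\|^2\ge cNR^{-2}\int\Theta_R|v|^2$. Taking $R=2^{k+1}$, we obtain
\[
cN\eta\;\mathbb P(\Theta_{2^k}\le\eta<\Theta_{2^{k+1}})\le4^k\,\E|\nabla\chi_k|^2 .
\]
Sum over $k$. The events on the left partition $\{\Theta_1\le\eta\}$. By the Cauchy--Schwarz inequality,
\[
\sum_k4^k|\nabla\chi_k|^2\le\frac C{N^3}\sum_{i\ne j}\sum_k\big|(\nabla\omega)(2^{-k}(x_i-x_j))\big|^2\le\frac CN .
\]
This proves the second assertion.
\end{proof}

We also need a standard concentration-compactness argument \cite{Lions}. Let $\mathcal V(u)$ be the interaction term of $\cE(u)$. Spreading shows that $e\le0$. From
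\begin{equation}\label{scale}
\cE(\sqrt\theta u)=\theta\cE(u)+\theta(\theta-1)\mathcal V(u)
\end{equation}
it follows that $e$ is continuous and that $e(\theta m)\le\theta e(m)$ for $\theta\ge1$.

\begin{proposition}\label{P8}
Suppose $u_k\ge0$, $\|u_k\|^2\to m>0$, $\cE(u_k)\to e(m)$ and $\liminf\int(\omega*u_k^2)u_k^2>0$. Then, after translations, a subsequence converges in $H^1$ to some $Q\in\cM_m$. Moreover, with $h_Q=-\Delta+w*Q^2$, there are $\mu<0$ and $c>0$ such that $h_QQ=\mu Q$ and
\begin{equation}\label{gap}
\langle u,(h_Q-\mu)u\rangle\ge c\operatorname{dist}_{H^1}(u,\mathbb CQ)^2\qquad(u\in H^1).
\end{equation}
\end{proposition}

\begin{proof}
The sequence is bounded in $H^1$, and some ball of fixed radius carries a fixed amount of its mass. After translations we obtain a weak limit $Q\ge0$ of mass $m'\in(0,m]$. Mass and energy split between $Q$ and $u_k-Q$, so $e(m)\ge\cE(Q)+e(m-m')$.

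Suppose $m'<m$, and put $\theta=m/m'$. Since $e(m-m')\ge(1-1/\theta)e(m)$, we get $\theta\cE(Q)\le e(m)\le0$. Hence $\mathcal V(Q)<0$, and \eqref{scale} gives $\cE(\sqrt\theta Q)<e(m)$, which is impossible. Thus $m'=m$. The sequence converges in $L^2$, and then in $H^1$ by convergence of the energy.

The Euler--Lagrange equation is $h_QQ=\mu Q$, with $\mu m=2e(m)-\|\nabla Q\|^2<0$. Since $Q\ge0$ and the essential spectrum of $h_Q$ is $[0,\infty)$, the number $\mu$ is its lowest eigenvalue, simple and isolated. This gives \eqref{gap}.
\end{proof}

\subsection{ \ }

The proof of Theorem \ref{T2} conditions on a small sample of the particles, a device used for de Finetti theorems in \cite{BH}.

\begin{proof}[Proof of Theorem \ref{T2}]
It suffices to consider a sequence of eigenvectors with $N\to\infty$ and $n/N\to m$. By Proposition \ref{P7}, $m>0$. Put $k=\lfloor\sqrt n\rfloor$ and $y=(x_2,\dots,x_{k+1})$. Let $\sigma_y$ be the conditional density of $x_1$ given $y$, and set
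\[
\rho_y=\frac nN\sigma_y=\E\big(|u_Y|^2\mid y\big),\qquad K_y=\E\big(\|\nabla u_Y\|^2\mid y\big).
\]
The convexity inequality for gradients \cite{HO} gives $K_y\ge\|\nabla\sqrt{\rho_y}\|^2$.

For $\xi\in\R^d$, let $Z'$ be the mean of $e^{\ii\xi\cdot x_i}$ over the $k$ observed indices, and let $Z''$ be its mean over the other indices $i<n$. Exchangeability gives $\E|Z'-Z''|^2\le C/k$. Also $\E(Z''\mid y)=\int e^{\ii\xi\cdot x}\sigma_y(x)\,dx$. Since $Z'$ is a function of $y$, it follows that
\[
\E\Big|Z''-\int e^{\ii\xi\cdot x}\sigma_y(x)\,dx\Big|^2\le C/k .
\]
The mean over all $n$ particles differs from $Z''$ by $O(k/n)$. Both $w$ and $\omega$ are Fourier transforms of finite measures. Integrating in $\xi$, we obtain
\begin{equation}\label{sample}
\E\Big|\frac1{N^2}\sum_{i\ne j}v(x_i-x_j)-\int(v*\rho_y)\rho_y\Big|\le CN^{-1/4},\qquad v\in\{w,\omega\}.
\end{equation}
For $v=w$ this yields
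\[
\frac\lambda N=\E\,\cE(\sqrt{\rho_y})+\E\big(K_y-\|\nabla\sqrt{\rho_y}\|^2\big)+O(N^{-1/4}).
\]
Since $\cE(\sqrt{\rho_y})\ge e(n/N)$, comparison with \eqref{upper} shows that $\lambda/N\to e(m)$ and that, in probability,
\begin{equation}\label{good}
\cE(\sqrt{\rho_y})\to e(m),\qquad K_y-\|\nabla\sqrt{\rho_y}\|^2\to0 .
\end{equation}
For $v=\omega$, \eqref{sample} and Proposition \ref{P7} give $\int(\omega*\rho_y)\rho_y\ge\eta/2$ with probability tending to one.

Take any sequence of values of $y$ along which this lower bound and \eqref{good} hold. By Proposition \ref{P8}, after translations and passage to a subsequence, $\sqrt{\rho_y}\to Q\in\cM_m$ in $H^1$. Therefore
\[
\E\big(\langle u_Y,(h_Q-\mu)u_Y\rangle\mid y\big)=K_y+\int(w*Q^2-\mu)\rho_y\longrightarrow\langle Q,(h_Q-\mu)Q\rangle=0 .
\]
By \eqref{gap} and $\|u_Y\|^2\to m$, the distance from $u_Y$ to $\{e^{\ii\theta}Q:\theta\in\R\}$ tends to zero in conditional probability. Since the sequence of values of $y$ was arbitrary, $\operatorname{dist}_{H^1}(u_Y,\cM_m)\to0$ in probability.
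\end{proof}

\subsection{ \ }

We turn to the dynamics. Let $\mathbf H_N$ be the operator \eqref{unif} with $n=N$, including the centre of mass. We now allow channels $\alpha$ with a single cluster, and take all cluster states from fixed orthonormal eigenbases. Let $\Psi_\alpha$ be the product of the cluster states and $\tau_\alpha$ the channel energy. Let $T_\alpha=-\sum_C|C|^{-1}\Delta_{z_C}$ be the kinetic energy of the cluster centres $z_C$.

Asymptotic completeness \cite{SS,Graf} states that for each $\Phi\in L^2(\R^{dN})$ there are square-summable functions $g_\alpha$ of the cluster centres such that
\begin{equation}\label{ac}
\lim_{t\to\infty}\Big\|e^{-\ii t\mathbf H_N}\Phi-\sum_\alpha\Psi_\alpha\,e^{-\ii t(\tau_\alpha+T_\alpha)}g_\alpha\Big\|=0 .
\end{equation}
We choose each element of the eigenbases to be either symmetric or orthogonal to all symmetric functions.

Let $m_*$ be the infimum of the masses of Hartree ground states. It is positive, because a ground state satisfies $\|\nabla Q\|^2\le|\mathcal V(Q)|\le C\|w\|_{L^{d/2}}\|Q\|^2\|\nabla Q\|^2$.

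\begin{theorem}\label{T3}
Let $d\ge3$, $w\in\cG$ and $0<\delta<m_*$. For all sufficiently large $N$ and every symmetric $\Phi\in L^2(\R^{dN})$, each channel that occurs in \eqref{ac} consists of single particles and at most $1/(m_*-\delta)$ bound clusters. Each of these clusters is a $\delta$-soliton.
\end{theorem}

\begin{proof}
The wave operator of a partition commutes with the permutations inside its clusters. Hence $g_\alpha=0$ unless all cluster states are symmetric. By Theorem \ref{T2}, each of these states is a $\delta$-soliton. In particular it contains at least $(m_*-\delta)N$ particles.
\end{proof}

Solitons do occur. If $e(1)<0$, which holds on a nonempty open set of potentials, then $E_N(w/N)<0$ for large $N$, and \eqref{hvz} produces at least one bound cluster.

Theorem \ref{T2} also shows the limits of the uniformization method. For $w\in\cG$, a soliton that does not minimize the energy is not the limit of the profiles $u_Y$ of any sequence of eigenvectors with $n\le N$. For the nonlinear equation, a related selection of the ground state is known for small solutions in an external potential, under a golden rule hypothesis \cite{SWein}. Theorem \ref{T3} requires no smallness, but it gives no bound on the relaxation time as $N$ grows.

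\section{Appendix}

\begin{proof}[Proof of Proposition \ref{P2}]
We adapt the commutator computation of \cite{FH} to polynomial weights. The operator $[H,D]-2(H-\lambda)$ is bounded. With $\chi$ as in (F1), we have $\|(1-\chi(H))v\|\le C\|(H-\lambda_0)v\|$. Since $K$ is compact and $\langle x\rangle^{-1}$ is injective, $\|Kv\|\le\varepsilon\|v\|+C_\varepsilon\|v\|_{-1}$ for every $\varepsilon>0$. Therefore (F1) implies, at $(w_0,\lambda_0)$,
\begin{equation}\label{mourre}
\langle v,[H,D]v\rangle\ge c\|v\|^2-C\|(H-\lambda)v\|^2-C\|v\|_{-1}^2,\qquad v\in\cD .
\end{equation}
Changing $(w,\lambda)$ slightly changes $H-\lambda$ and $[H,D]$ by bounded operators of small norm. So \eqref{mourre} holds, with new constants, on a neighbourhood $U\times I$.

For $s\ge1$ and $u\in\cD$, put $v=\langle x\rangle^su$, $f=\langle x\rangle^s(H-\lambda)u$ and $g=s\langle x\rangle^{-2}$. Then
\[
(H-\lambda)v=f-2gDv-qv,\qquad q=x\cdot\nabla g-g^2|x|^2 ,
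\]
and both $q$ and $x\cdot\nabla q$ are $O(\langle x\rangle^{-2})$. Since $D$ is skew-symmetric,
\begin{align*}
\langle v,[H,D]v\rangle&=2\operatorname{Re}\langle(H-\lambda)v,Dv\rangle\\
&=2\operatorname{Re}\langle f,Dv\rangle-4\|g^{1/2}Dv\|^2+\langle v,(x\cdot\nabla q)v\rangle\\
&\le\|g^{-1/2}f\|^2+C_s\|v\|_{-1}^2 .
\end{align*}
The elliptic bound $\|\nabla u\|_{s-1}\le C_s(\|(H-\lambda)u\|_{s-1}+\|u\|_{s-1})$ gives $\|(H-\lambda)v\|\le C_s(\|f\|+\|v\|_{-1})$. Inserting both estimates in \eqref{mourre}, we find
\[
\|u\|_s\le C_s\big(\|(H-\lambda)u\|_{s+1}+\|u\|_{s-1}\big).
\]
Iteration proves \eqref{est1}.

By \eqref{est1}, it suffices to prove \eqref{est2} for $s=0$ on a smaller neighbourhood. If this failed, there would be $(w_k,\lambda_k)\to(w_0,\lambda_0)$ and $u_k$ with $\|u_k\|=1$, $\Pi u_k=0$ and $\|(H(w_k)-\lambda_k)u_k\|_2\to0$. The $u_k$ are bounded in $H^2$, and by \eqref{est1} also in the norm $\|\cdot\|_1$. A subsequence therefore converges in $L^2$ to a normalized element of $\ker(H(w_0)-\lambda_0)$ that is orthogonal to this kernel. This is a contradiction.
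\end{proof}

\begin{proof}[Proof of Proposition \ref{P4}]
We first construct a bounded $\varphi_0\notin L^2$ in the sector with $(H-\lambda)\varphi_0\in\cR$. Take the channel of energy $\Sigma_n^\pi$ described in Section 2.3. Write $x=(x',z)$, where $x'$ denotes the internal coordinates of the clusters and $z\in X_a\subset X$ the positions of their centres. The product $\Psi_a(x')$ of the cluster states is a Schwartz function, by (F2) and $w\in\cG_0$. Put $k=(\lambda-\Sigma_n^\pi)^{1/2}>0$ and $\nu=\dim X_a$.

Choose a generic unit vector $z_0\in X_a$, and a narrow closed cone $\mathcal C\subset X_a$ about it on which the cluster centres are distinct for $z\ne0$. Let $\theta_0\ne0$ be a smooth function on the unit sphere $\mathbb S$ of $X_a$, supported in $\mathcal C$. Define
\[
2\ii k(j+1)\theta_{j+1}=\big(\Delta_{\mathbb S}+j(j+1)-\tfrac14(\nu-1)(\nu-3)\big)\theta_j .
\]
Borel summation gives a smooth bounded function $h$, supported in $\mathcal C$, with
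\[
h(z)\sim e^{\ii k|z|}|z|^{-(\nu-1)/2}\sum_{j\ge0}\theta_j(z/|z|)|z|^{-j},
\]
such that $(-\Delta-k^2)h$ is a Schwartz function. Note that $h\notin L^2$. For $\varphi_1=\Psi_a(x')h(z)$ we have $(H-\lambda)\varphi_1\in\cR$, because on $\mathcal C$ the potentials between different clusters decrease rapidly after multiplication by $\Psi_a$.

Let $\varphi_0$ be the projection of $\varphi_1$ onto the sector. Since $z_0$ is generic, its stabilizer in $\Gamma$ is generated by the permutations inside clusters and, only for two clusters of equal size, their interchange composed with the reflection. In that case the two cluster states are equal and $\pi=\vartheta^{n/2}$. So each element of the stabilizer contributes the same term $\varphi_1/|\Gamma|$ to $\varphi_0$. If $\mathcal C$ is narrow, every other element maps $\mathcal C$ to a cone that meets it only at the origin. Its contribution decreases rapidly on $\{|x'|\le R,\ z\in\mathcal C\}$ for each $R$. Hence $\varphi_0\notin L^2$.

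Put $f=(H-\lambda)\varphi_0$, and note that $\langle\Psi,f\rangle=0$. By \eqref{est2}, the image under $H-\lambda$ of the functions of $\cD$ in the sector is closed in $\cR$. There are two cases.

If $f=(H-\lambda)u$ for such a function $u$, then $\varphi=\varphi_0-u$ is a solution outside $L^2$. Otherwise, the Hahn--Banach theorem gives $\varphi$ in the sector, with $\|\varphi\|_{-s}<\infty$ for some $s$, which annihilates that image and satisfies $\langle\varphi,f\rangle\ne0$. This $\varphi$ also solves $(H-\lambda)\varphi=0$.

In neither case is $\varphi$ a multiple of $\Psi$. Subtracting a multiple of $\Psi$ makes $\langle\varphi,\Psi\rangle=0$.
\end{proof}

\end{document}
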